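\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,enumitem,a4wide}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=black}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\s}{\mathrm{s}}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\Ent}{\mathcal{S}}
\newcommand{\ZZ}{\mathcal{Z}}
\renewcommand{\O}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{corr}[prop]{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{assump}{Assumptions}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

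\title{The area law up to logarithms: free energy estimates and entropy bounds for the Heisenberg antiferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the ground state of the quantum Heisenberg antiferromagnet obeys the area law up to a logarithmic correction, in every dimension $d$ and for every spin: the entanglement entropy of a cube of side $L$ lies between $cL^{d-1}$ and $CL^{d-1}\log^2L$, uniformly in the size of the system. No spectral gap, decay of correlations or bound on the specific heat is assumed. The proof is a multi-scale argument in which each site is assigned a temperature roughly inverse to its distance to the boundary. Its main input is a new estimate on the free energy at low temperature, obtained by comparison with a number variance.
\end{abstract}

\tableofcontents

\section{Introduction}

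This article is concerned with the \emph{entanglement entropy} of an interacting system which has, in general, no spectral gap. Let $\Lambda=(\Z/N\Z)^d$ be a discrete torus. Each site $x\in\Lambda$ carries the space $\C^{2\s+1}$ and the usual spin operators $S^1_x,S^2_x,S^3_x$. We consider the Hamiltonian
\begin{equation}\label{H}
H:=\sum_{xy}h_{xy},\qquad h_{xy}:=S^1_xS^1_y+S^2_xS^2_y+\Delta S^3_xS^3_y,
\end{equation}
where the sum runs over the $d|\Lambda|$ nearest-neighbour edges. The case $\Delta=1$ is the \emph{Heisenberg antiferromagnet}. Our hypotheses are the following.

\begin{assump}\label{ass}
The dimension $d\ge1$, the spin $\s\in\{\frac12,1,\frac32,\dots\}$ and the anisotropy $\Delta\in(0,1]$ are fixed. The side $N\ge4$ is even.
\end{assump}

The lowest eigenvalue $E_0$ of $H$ is simple. This is classical for $\Delta=1$ \cite{LM}, and it also follows from Theorem~\ref{thm:p} below. Let $\psi$ be the normalised ground state. For $\Omega\subset\Lambda$, the reduced state and its entropy are
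\[
\rho_\Omega:=\tr_{\Lambda\setminus\Omega}|\psi\rangle\langle\psi|,\qquad \Ent_\Omega:=-\tr\rho_\Omega\log\rho_\Omega .
\]
We write $\partial\Omega$ for the set of edges with exactly one endpoint in $\Omega$.

One always has $\Ent_\Omega\le|\Omega|\log(2\s+1)$, and this is the right order for a typical vector. Ground states of natural local Hamiltonians are expected to satisfy instead an \emph{area law}: $\Ent_\Omega$ should be of order $|\partial\Omega|$, possibly with a logarithmic correction; see the survey \cite{ECP}. In the presence of a uniform spectral gap, this is a theorem of Hastings \cite{Has1} for $d=1$, and the case $d=2$ is treated in the recent preprint \cite{OAI}. Without a gap, most rigorous results concern quasi-free states, for which the question reduces to one-particle spectral theory. For instance, the entropy of a free Fermi gas in a region of size $L$ is of order $L^{d-1}\log L$ \cite{LSS,DL,MZ}.

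The Heisenberg antiferromagnet is the basic example which falls in neither class. Its ground state is known to have N\'eel order for $d\ge3$, and for $d=2$ with $\s\ge1$ \cite{DLS,NP,KLS}. In these cases the gap is $\O(|\Lambda|^{-1})$ \cite{HL}. Spin wave theory, numerical simulations and field theory all predict an area law for $d\ge2$ \cite{SLRL,KHMS,MG}. However, to our knowledge, not even a bound $\O(L^{d-\epsilon})$ for a cube of side $L$ has been proved for this model in any dimension $d\ge2$. We establish the predicted law up to a factor $\log^2L$.

\subsection{Statement of results}

In what follows, $c$ and $C$ are positive constants which depend only on $(d,\s,\Delta)$.

\begin{theorem}\label{thm:ent}
Under Assumptions~\ref{ass}, let $\Omega\subsetneq\Lambda$ and let $r_x=\dist(x,\Lambda\setminus\Omega)$ for the graph distance. Then
\begin{equation}\label{main}
c\,|\partial\Omega|\le\Ent_\Omega\le C\sum_{x\in\Omega}\frac{\log(2+r_x)}{r_x}.
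\end{equation}
In particular, if $\Omega$ is a cube of side $L$ with $2\le L<N$,
\[
c\,L^{d-1}\le\Ent_\Omega\le C\,L^{d-1}\log^2L .
\]
\end{theorem}

The proof makes no use of long-range order, and it covers the spin $\frac12$ model on the square lattice. The upper bound also holds for the N\'eel states of the infinite system (Remark~\ref{rem:inf}). For sets of arbitrary shape, we lose one more logarithm.

\begin{corr}\label{cor:sets}
Under Assumptions~\ref{ass}, if $\Omega$ is contained in a cube of side $L$ with $2\le L\le N/2$, then $\Ent_\Omega\le C|\partial\Omega|\log^3L$.
\end{corr}

The upper bound in Theorem~\ref{thm:ent} comes from two statements about the function
\begin{equation}\label{p}
p(\beta):=\frac1{|\Lambda|}\log\tr e^{-\beta(H-E_0)},\qquad\beta\ge0 .
\end{equation}
This function measures the number of low-lying states. It is $\beta$ times the difference between the ground state energy and the free energy per site, and $0\le p\le\log(2\s+1)$.

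\begin{theorem}\label{thm:p}
Under Assumptions~\ref{ass}, for every $\beta\ge3$,
\[
p(\beta)\le\frac{4\log^2\beta}{d\Delta\beta}+\frac{8\s}{\beta}.
\]
\end{theorem}

The second statement bounds the entanglement entropy by a thermodynamic functional, in which the temperature is allowed to vary in space. Let $\en:=E_0/(d|\Lambda|)$ be the ground state energy per edge, so that $-3\s^2\le\en\le0$.

\begin{theorem}\label{thm:loc}
Under Assumptions~\ref{ass}, for every $\Omega\subset\Lambda$ and every $f:\Lambda\to\R_+$ which vanishes outside $\Omega$,
\begin{equation}\label{loc}
\Ent_\Omega\le\sum_{x\in\Omega}p(f_x^2)+\frac{|\en|}2\sum_{xy}(f_x-f_y)^2 .
\end{equation}
\end{theorem}

\subsection{Organisational remarks}

Subsection~\ref{sec:rel} describes the origin of the method, and Subsection~\ref{sec:conj} explains what is missing in order to remove the logarithms. Section~\ref{sec:RP} sets the notation and collects the consequences of reflection positivity that we need. Theorem~\ref{thm:p} is proved in Section~\ref{sec:p}. Theorem~\ref{thm:loc}, Theorem~\ref{thm:ent} and Corollary~\ref{cor:sets} are proved in Section~\ref{sec:ent}. Appendix~\ref{sec:LY} contains a proof of the version of the Lee--Yang theorem used in Section~\ref{sec:p}.

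\subsection{Relation to free fermions and to thermodynamic bounds}\label{sec:rel}

Our starting point is the multi-scale argument of Deleporte and Lambert \cite[Section~5]{DL} for free fermions. They decompose space according to the distance to $\partial\Omega$, and the spectrum according to the distance to the Fermi level. In microscopic units, the layer at distance $r$ matters only in combination with the energy window of width $1/r$. Counting the states in that window, one finds that each scale contributes an area term. The entropy is then compared with the number variance.

There is no one-particle projection to decompose for the model \eqref{H}, but the same scheme can be carried out. The energy window of width $1/r$ is replaced by a temperature close to $1/r$, which Theorem~\ref{thm:loc} permits. The count of states is replaced by Theorem~\ref{thm:p}, which we deduce from a bound on the variance of a conserved particle number.

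Thermodynamic quantities have been used before to bound entanglement, by Hastings \cite{Has2}, Masanes \cite{Mas}, Brand\~ao and Cramer \cite{BC}, and Garratt and Abanin \cite{GA}. These works take information on the density of states or on the specific heat as an input. Moreover, a single temperature is not enough here. With $f$ constant on a cube, \eqref{loc} would only give $L^{d-1+1/(d+1)}$, even if one knew that $p(\beta)=\O(\beta^{-d})$. The picture of a local temperature $1/r$ comes from the Bisognano--Wichmann theorem. It underlies a heuristic derivation of the area law by Swingle and McGreevy \cite{SM}, and it has been tested numerically on lattice models in \cite{GMCD}. Theorem~\ref{thm:loc} turns this picture into an inequality.

Our tools are classical. The chessboard estimate and Gaussian domination are due to Fr\"ohlich, Israel, Lieb and Simon \cite{FILS} and to Dyson, Lieb and Simon \cite{DLS}. The Lee--Yang theorem for quantum spins is due to Asano \cite{Asa} and to Suzuki and Fisher \cite{SF}. Proposition~\ref{prop:LT} compares a longitudinal correlation with a transverse one; for classical rotators, inequalities of this kind go back to Dunlop and Newman \cite{DN}. We derive it from the Rayleigh inequality for stable polynomials, as in the theory of negative dependence \cite{BBL}.

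\subsection{The strict area law \& spin waves}\label{sec:conj}

We do not expect the factor $\log^2L$ to be sharp. For $d=1$ and half-integer spin, conformal field theory predicts a single logarithm \cite{CC}. For $d\ge2$ there should be none, and \emph{we do not prove this strict form of the area law}. Theorem~\ref{thm:loc} reduces it to a question about $p_\infty:=\lim_{N\to\infty}p$. Spin wave theory predicts that $p_\infty(\beta)$ is of order $\beta^{-d}$, and the following weaker statement would be enough.

\begin{conj}\label{conj}
If $d\ge2$, there is $\epsilon>0$ such that $p_\infty(\beta)=\O(\beta^{-1-\epsilon})$ as $\beta\to\infty$.
\end{conj}

Indeed, taking $f_x^2=r_x^{a}$ with $\frac1{1+\epsilon}<a<1$ in \eqref{loc} would then give $\Ent_\Omega=\O(L^{d-1})$ for cubes in the infinite system. It is necessary to let $N\to\infty$ first: as a bound uniform in $N$, Theorem~\ref{thm:p} is optimal up to the logarithm in the N\'eel ordered cases (Remark~\ref{rem:gap}).

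\section{Reflection positivity and number variance}\label{sec:RP}

\subsection{Notation}\label{sec:not}

We use the eigenbasis of $S^3$, in which $S^1$, $iS^2$ and $S^3$ are real matrices, and we set $S^\pm=S^1\pm iS^2$. Traces and entropies are invariant under conjugation by a product of one-site unitaries. We fix the following conventions.
\begin{enumerate}[leftmargin=*]
\item We rotate the spins of the odd sublattice by $\pi$ around the third axis. Thus, from now on,
\begin{equation}\label{h}
h_{xy}=-\big(S^1_xS^1_y+S^2_xS^2_y-\Delta S^3_xS^3_y\big).
\end{equation}
\item We set
\[
Q:=\sum_xS^3_x,\qquad M^\pm:=\frac12\sum_xS^\pm_x,\qquad M:=M^++M^-=\sum_xS^1_x .
\]
The operator $Q$ plays the role of a particle number. It commutes with $H$, and for $a\in\C$,
\begin{equation}\label{U1}
e^{aQ}S_x^\pm e^{-aQ}=e^{\pm a}S_x^\pm .
\end{equation}
\item The \emph{reflection frame} is obtained by further rotating the odd spins by $\pi$ around the first axis. In this frame $M$ is unchanged, while
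\begin{equation}\label{frame}
h_{xy}=-\big(S^1_xS^1_y+(iS^2_x)(iS^2_y)+\Delta S^3_xS^3_y\big),\qquad Q=\sum_x(-1)^xS^3_x .
\end{equation}
Here $(-1)^x$ is $1$ on the even sublattice and $-1$ on the odd one.
\item Given $\beta>0$, we set $T:=e^{-\beta(H-E_0)/2}$. Then $0<T\le1$ and $\log\tr T^2=|\Lambda|p(\beta)$.
\end{enumerate}

\subsection{The chessboard estimate}

We need the estimate of \cite{FILS} for products of several exponentials, so we recall its proof. Let $\mathcal E$ be a finite set of labels. To each $\alpha\in\mathcal E$, associate finitely many \emph{real} matrices $D_k(\alpha)$ and $C_{k,i}(\alpha)$ acting on $\C^{2\s+1}$, where $1\le k\le m$. For $\ell:\Lambda\to\mathcal E$, define
\[
Z(\ell):=\tr\prod_{k=1}^m\exp\Big(\sum_xD_k(\ell_x)_x+\sum_{xy}\sum_iC_{k,i}(\ell_x)_x\,C_{k,i}(\ell_y)_y\Big),
\]
where the last subscript is the site on which a matrix acts. We write $Z_\alpha$ for the value of $Z$ at the constant labelling $\alpha$.

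\begin{prop}\label{prop:chess}
If $Z_\alpha>0$ for every $\alpha\in\mathcal E$, then $|Z(\ell)|\le\prod_{x\in\Lambda}Z_{\ell_x}^{1/|\Lambda|}$ for every $\ell$.
\end{prop}

\begin{proof}
Cut $\Lambda$ into two halves $\Lambda_\pm$ by two opposite coordinate hyperplanes which bisect edges, and let $\theta$ be the reflection which exchanges the halves. We identify their Hilbert spaces by means of $\theta$. Each exponent then has the form $A\otimes1+1\otimes A'+\sum_jB_j\otimes B'_j$. Here $A$ and $B_j$ are real matrices determined by $\ell|_{\Lambda_+}$, and $A',B_j'$ are determined in the same way by $\ell\circ\theta|_{\Lambda_+}$. The exponential of this operator is
\[
\lim_{n\to\infty}\Big[\big(e^{A/n}\otimes e^{A'/n}\big)\Big(1+\sum_j\frac{B_j}{\sqrt n}\otimes\frac{B'_j}{\sqrt n}\Big)\Big]^n .
\]
Expanding the products and factorising each trace, we get
\[
Z(\ell)=\lim_{n\to\infty}\sum_\nu t_{n,\nu}\big(\ell|_{\Lambda_+}\big)\,t_{n,\nu}\big(\ell\circ\theta|_{\Lambda_+}\big)
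\]
for some real-valued functions $t_{n,\nu}$. Let $\ell^\pm$ be the $\theta$-invariant labelling which agrees with $\ell$ on $\Lambda_\pm$. The Cauchy--Schwarz inequality gives $Z(\ell)^2\le Z(\ell^+)Z(\ell^-)$.

The ratio $\mathcal R(\ell):=|Z(\ell)|\prod_xZ_{\ell_x}^{-1/|\Lambda|}$ satisfies the same inequality. Hence, if $\ell$ maximises $\mathcal R$, so do $\ell^+$ and $\ell^-$. Suppose that a maximiser is constant on a box, one side of which is at most $N/2$. Reflecting across the corresponding face, we obtain a maximiser which is constant on a box where this side is doubled. Starting from a single site, and shortening a side to $N/2$ when necessary, we reach a constant maximiser. Therefore $\max\mathcal R=1$.
\end{proof}

\subsection{Number variance in the presence of sources}

Fix $\beta>0$. With the convention \eqref{h}, we introduce the entire function
\begin{equation}\label{Z}
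\ZZ(u_+,u_-,v_+,v_-):=\tr\big(T\,e^{u_+M^++u_-M^-}\,T\,e^{v_+M^++v_-M^-}\big).
\end{equation}
For $u,v>0$ one has $\ZZ(u,u,v,v)=\tr(Te^{uM}Te^{vM})>0$, and by \eqref{U1},
\begin{equation}\label{Za}
\ZZ(ue^a,ue^{-a},v,v)=\tr\big(Te^{aQ}\,e^{uM}\,Te^{-aQ}\,e^{vM}\big).
\end{equation}
We define
\[
\mathcal V(u,v):=\partial_a^2\log\ZZ(ue^a,ue^{-a},v,v)\big|_{a=0}.
\]
The trace \eqref{Za} describes a circle of imaginary time, divided into two arcs by the sources $e^{uM}$ and $e^{vM}$. The number $Q$ is conserved along each arc, and $\mathcal V$ is the variance of the difference between its two values. Gaussian domination bounds this variance regardless of the strength of the sources.

\begin{prop}\label{prop:var}
For all $u,v>0$, one has $\displaystyle\mathcal V(u,v)\le\frac{|\Lambda|}{d\Delta\beta}$.
\end{prop}

\begin{proof}
We work in the reflection frame \eqref{frame}. For $g:\Lambda\to\R$, let
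\[
H(g):=-\sum_{xy}\Big(S^1_xS^1_y+(iS^2_x)(iS^2_y)+\Delta(S^3_x-g_x)(S^3_y-g_y)\Big)+d\Delta\sum_x\big(g_x^2-2g_xS^3_x\big),
\]
and
\[
Z(g):=\tr\big(e^{-\beta H(g)/2}\,e^{uM}\,e^{-\beta H(-g)/2}\,e^{vM}\big).
\]
Since $\Delta>0$, this has the form required in Proposition~\ref{prop:chess}, with $m=4$ and labels $g_x$. If $g$ is constant, then $H(g)=H$. Hence $Z(g)\le Z(0)$ for every $g$.

We choose $g_x=\gamma(-1)^x$ with $\gamma\in\R$. Then
\[
H(\pm g)=H\mp4d\Delta\gamma\,Q+2d\Delta\gamma^2|\Lambda| .
\]
With $a=2d\Delta\beta\gamma$, formula \eqref{Za} and the bound $Z(g)\le Z(0)$ give
\[
\ZZ(ue^a,ue^{-a},v,v)\le\ZZ(u,u,v,v)\exp\Big(\frac{a^2|\Lambda|}{2d\Delta\beta}\Big),\qquad a\in\R .
\]
There is equality at $a=0$. The claim follows by comparing the second derivatives of the logarithms at this point.
\end{proof}

\section{Free energy at low temperature: Proof of Theorem~\ref{thm:p}}\label{sec:p}

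The proof has three steps.
\begin{itemize}[leftmargin=*]
\item In Section~\ref{sec:cut}, we observe that a source of infinite strength is a projection of rank one. Consequently, $p(\beta)$ is bounded by the interaction between two such sources.
\item In Section~\ref{sec:LT}, we show that each pair of dyadic scales of $(u,v)$ contributes to this interaction at most a multiple of the number variance.
\item In Section~\ref{sec:sum}, we discard the very weak and the very strong sources, and we sum over the $\O(\log^2\beta)$ remaining pairs of scales.
\end{itemize}

The last two steps rely on the following form of the Lee--Yang theorem, which is proved in Appendix~\ref{sec:LY}. Let $\HH:=\{z\in\C:\operatorname{Re}z>0\}$.

\begin{prop}\label{prop:LY}
The function $\ZZ$ is the limit, locally uniformly on $\C^4$, of polynomials $\ZZ_k$ with real coefficients which have no zero in $\HH^4$ and satisfy
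\begin{equation}\label{inv}
\ZZ_k(\lambda u_+,\lambda^{-1}u_-,\lambda v_+,\lambda^{-1}v_-)=\ZZ_k(u_+,u_-,v_+,v_-),\qquad\lambda\in\C\setminus\{0\}.
\end{equation}
In particular, $\ZZ$ satisfies \eqref{inv} and has no zero in $\HH^4$.
\end{prop}

\subsection{Reduction to the interaction between two sources}\label{sec:cut}

Let $n:=2\s|\Lambda|$ and $\mathcal N:=\s|\Lambda|-M$. The spectrum of $\mathcal N$ is $\{0,1,\dots,n\}$, and its kernel is spanned by the unit vector $\Phi$ in which all spins point along the first axis. The operators $W_u:=e^{-u\mathcal N}$ decrease from $W_0=1$ to $W_\infty=|\Phi\rangle\langle\Phi|$. We set
\[
G(u,v):=\log\tr\big(TW_uTW_v\big),\qquad u,v\in[0,\infty].
\]
The trace is at least $\langle\Phi,T\Phi\rangle^2>0$. Thus $G$ is continuous on $[0,\infty]^2$, symmetric, and non-increasing in each variable. For finite $u,v$,
\begin{equation}\label{GZ}
G(u,v)=\log\ZZ(u,u,v,v)-\s|\Lambda|(u+v).
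\end{equation}

\begin{lem}\label{lem:cut}
One has $|\Lambda|p(\beta)\le G(0,0)-2G(0,\infty)+G(\infty,\infty)$.
\end{lem}

\begin{proof}
By definition,
\[
G(0,0)=|\Lambda|p(\beta),\qquad G(0,\infty)=\log\langle\Phi,T^2\Phi\rangle,\qquad G(\infty,\infty)=2\log\langle\Phi,T\Phi\rangle .
\]
Since $T^2\le T$, we have $2G(0,\infty)\le G(\infty,\infty)$.
\end{proof}

\subsection{Comparison with the number variance}\label{sec:LT}

\begin{prop}\label{prop:LT}
For all $u,v\in(0,\infty)$, one has $uv\,\partial_u\partial_vG(u,v)\le\mathcal V(u,v)$.
\end{prop}

\begin{proof}
We first claim that, at the point $(u,u,v,v)$,
\begin{equation}\label{ray}
\partial_{u_+}\partial_{v_+}\log\ZZ\le0,\qquad\partial_{u_-}\partial_{v_-}\log\ZZ\le0 .
\end{equation}
Take $k$ so large that $\ZZ_k(u,u,v,v)>0$, and let $P(z,w):=\ZZ_k(z,u,w,v)$. Suppose that $z$ and $w$ have positive imaginary parts. If $\lambda=e^{-i\vartheta}$ with $\vartheta<\frac\pi2$ close enough to $\frac\pi2$, then $(\lambda z,\lambda^{-1}u,\lambda w,\lambda^{-1}v)\in\HH^4$. Hence $P(z,w)\ne0$ by Proposition~\ref{prop:LY}.

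It follows that, when $\operatorname{Im}w>0$, the roots $z_j$ of $P(\cdot,w)$ lie in the closed lower half-plane, so that
\[
\operatorname{Im}\frac{\partial_zP}{P}(z,w)=\sum_j\operatorname{Im}\frac1{z-z_j}\le0\qquad\text{for }\operatorname{Im}z>0 .
\]
We let $z\to u$. Near $v$, the function $w\mapsto(\partial_zP/P)(u,w)$ is holomorphic, it is real on the real axis, and its imaginary part is non-positive above the axis. Its derivative at $v$ is therefore non-positive. Letting $k\to\infty$, we obtain the first inequality in \eqref{ray}. The second one is proved in the same way, with $P(z,w)=\ZZ_k(u,z,v,w)$ and $\lambda=e^{i\vartheta}$.

Consider now the commuting vector fields $X_\pm=u_\pm\partial_{u_\pm}$ and $Y_\pm=v_\pm\partial_{v_\pm}$. They satisfy
\[
(X_++X_-)(Y_++Y_-)=2X_+Y_++2X_-Y_--(X_+-X_-)(Y_+-Y_-).
\]
Moreover, differentiating \eqref{inv} at $\lambda=1$ shows that $(Y_+-Y_-)\log\ZZ=-(X_+-X_-)\log\ZZ$ near $(u,u,v,v)$. By \eqref{ray}, at this point,
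\[
(X_++X_-)(Y_++Y_-)\log\ZZ\le(X_+-X_-)^2\log\ZZ .
\]
The left-hand side is $uv\,\partial_u\partial_vG$ by \eqref{GZ}, and the right-hand side is $\mathcal V(u,v)$.
\end{proof}

\subsection{Summation over scales}\label{sec:sum}

\begin{lem}\label{lem:ends}
For all $\delta,R\in(0,\infty)$ and $v\in[0,\infty]$,
\[
G(0,v)\le G(\delta,v)+n\delta,\qquad G(R,v)\le G(\infty,v)+ne^{-R}.
\]
\end{lem}

\begin{proof}
The first bound holds because $W_\delta\ge e^{-n\delta}$ and $TW_vT\ge0$. For the second one, we may assume by continuity that $0<v<\infty$. The function $q(\zeta):=\tr(T\zeta^{\mathcal N}TW_v)$ is a polynomial of degree at most $n$, and $q(0)=e^{G(\infty,v)}>0$. For $u\in\HH$,
\[
q(e^{-u})=e^{-\s|\Lambda|(u+v)}\ZZ(u,u,v,v)\ne0
\]
by Proposition~\ref{prop:LY}. Thus the roots $\zeta_j$ of $q$ satisfy $|\zeta_j|\ge1$, and
\[
\frac{q(e^{-R})}{q(0)}=\prod_j\Big|1-\frac{e^{-R}}{\zeta_j}\Big|\le(1+e^{-R})^n\le\exp(ne^{-R}).\qedhere
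\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:p}]
Let $0<\delta<R<\infty$. By Lemma~\ref{lem:ends} and the symmetry and monotonicity of $G$,
\[
G(0,0)\le G(\delta,\delta)+2n\delta,\qquad G(0,\infty)\ge G(\delta,R)-ne^{-R},\qquad G(\infty,\infty)\le G(R,R).
\]
By Propositions~\ref{prop:LT} and~\ref{prop:var},
\[
G(\delta,\delta)-2G(\delta,R)+G(R,R)=\int_\delta^R\!\!\int_\delta^R\partial_u\partial_vG\,\dd u\,\dd v\le\frac{|\Lambda|}{d\Delta\beta}\log^2(R/\delta).
\]
Inserting these estimates in Lemma~\ref{lem:cut}, we obtain
\[
p(\beta)\le\frac{\log^2(R/\delta)}{d\Delta\beta}+4\s\big(\delta+e^{-R}\big).
\]
For $\beta\ge3$ we choose $\delta=1/\beta$ and $R=\log\beta$. Then $0<\log(R/\delta)\le2\log\beta$, and the theorem follows.
\end{proof}

\begin{rem}\label{rem:gap}
We have not used the uniqueness of the ground state. Let $E_1$ be the second eigenvalue of $H$, counted with multiplicity. Then $\log(1+e^{-\beta(E_1-E_0)})\le|\Lambda|p(\beta)$. By Theorem~\ref{thm:p}, the right-hand side is at most $\frac14$ for $\beta=C|\Lambda|\log^2|\Lambda|$ with $C$ large. Hence
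\[
E_1-E_0\ge\frac{c}{|\Lambda|\log^2|\Lambda|}.
\]
Conversely, in the N\'eel ordered cases one has $E_1-E_0\le C/|\Lambda|$ \cite{HL}, so that $p(\beta)\ge c/\beta$ at $\beta=|\Lambda|$.
\end{rem}

\section{Local temperatures \& entropy estimates}\label{sec:ent}

\subsection{Proof of Theorem~\ref{thm:loc}}

We compare $\rho_\Omega$ with the Gibbs state of
\[
K:=\sum_{xy}f_xf_y\,h_{xy}.
\]
Since $f$ vanishes outside $\Omega$, this operator acts only on the spins in $\Omega$. The inverse temperature of an edge is the geometric mean of those of its endpoints, and this choice makes the chessboard estimate applicable. Indeed, in the reflection frame \eqref{frame}, we can use Proposition~\ref{prop:chess} with $m=1$, labels $f_x$, $D_1=0$ and
\[
C_{1,1}(\alpha)=\alpha S^1,\qquad C_{1,2}(\alpha)=\alpha\,iS^2,\qquad C_{1,3}(\alpha)=\alpha\sqrt\Delta\,S^3 .
\]
We obtain
\[
\log\tr e^{-K}\le\sum_{x\in\Lambda}\frac1{|\Lambda|}\log\tr e^{-f_x^2H}.
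\]
Each site outside $\Omega$ contributes $\log(2\s+1)$ to both sides. Writing $\tr_\Omega$ for the trace over the spins in $\Omega$ and using \eqref{p}, we are left with
\begin{equation}\label{LDA}
\log\tr_\Omega e^{-K}\le\sum_{x\in\Omega}\big(p(f_x^2)-d\,\en f_x^2\big).
\end{equation}

The ground state is unique, so it is invariant under the symmetries of the torus (before the rotations of Section~\ref{sec:not}). Hence $\langle\psi,h_{xy}\psi\rangle=\en$ for every edge. By the Gibbs variational principle and \eqref{LDA},
\[
\Ent_\Omega\le\tr_\Omega(\rho_\Omega K)+\log\tr_\Omega e^{-K}\le\sum_{x\in\Omega}p(f_x^2)+\en\Big(\sum_{xy}f_xf_y-d\sum_xf_x^2\Big).
\]
The last bracket equals $-\frac12\sum_{xy}(f_x-f_y)^2$. Since $\en\le0$, this is \eqref{loc}. \qed

\subsection{Multi-scale argument: upper bound in Theorem~\ref{thm:ent}}\label{sec:upper}

Theorem~\ref{thm:p} and the bound $p\le\log(2\s+1)$ imply that
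\begin{equation}\label{pall}
p(\beta)\le C\,\frac{\log^2(2+\beta)}\beta,\qquad\beta>0 .
\end{equation}
We apply Theorem~\ref{thm:loc} with $f_x=F(r_x)$, where $F(r):=\sqrt{r\log(2+r)}$. This function vanishes outside $\Omega$. For every integer $r\ge1$, by \eqref{pall} and the mean value theorem,
\[
p\big(F(r)^2\big)\le C\,\frac{\log(2+r)}r,\qquad
\big(F(r)-F(r-1)\big)^2\le\frac{\big(F(r)^2-F(r-1)^2\big)^2}{F(r)^2}\le C\,\frac{\log(2+r)}r .
\]
If $f$ takes different values at the endpoints of an edge, they can be named so that $x\in\Omega$ and $r_y=r_x-1$. Each $x$ belongs to $2d$ edges, so the upper bound in \eqref{main} follows.

A cube of side $L$ has at most $2dL^{d-1}$ sites with a given value of $r_x$, and $r_x\le L$. The layer $\{2^j\le r_x<2^{j+1}\}$ therefore contributes $\O((1+j)L^{d-1})$. The sum over $0\le j\le\log_2L$ is $\O(L^{d-1}\log^2L)$. \qed

\begin{rem}\label{rem:inf}
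The inequality \eqref{LDA} does not involve the state, and we may let $N\to\infty$ in it. Let $\en_\infty=\lim_{N\to\infty}\en$. The same proof gives the upper bound in \eqref{main}, for all finite $\Omega\subset\Z^d$, in every state of the infinite system in which each edge has energy $\en_\infty$. This includes the weak limits of the states $\psi$. It also includes the N\'eel states, obtained by adding a staggered field and removing it after the limit $N\to\infty$.
\end{rem}

\subsection{Lower bound in Theorem~\ref{thm:ent}}

We use the squashed entanglement $E_{\rm sq}$ of a bipartite state, through the following properties. It equals the entanglement entropy for pure states, it does not increase when a subsystem of either party is discarded, and it is superadditive \cite{CW}:
\[
E_{\rm sq}(A_1A_2:B_1B_2)\ge E_{\rm sq}(A_1:B_1)+E_{\rm sq}(A_2:B_2).
\]
In fixed finite dimension, it is continuous \cite{AF} and it vanishes only on separable states \cite{BCY}.

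We first check that $\en\le-\s^2-c$. Let $|\mu\rangle$ be the eigenvectors of $S^1$, with the usual phases for the ladder operators $S^2\pm iS^3$. Take a perfect matching of $\Lambda$, and put each matched pair in the state
\[
\cos t\,|\s\rangle\otimes|\s\rangle+\sin t\,|\s-1\rangle\otimes|\s-1\rangle .
\]
By \eqref{h}, a matched edge has energy $-\s^2-\s(1+\Delta)t+\O(t^2)$. The one-site marginals are $|\s\rangle\langle\s|+\O(t^2)$, so every other edge has energy $-\s^2+\O(t^2)$. Choosing $t>0$ small proves the claim.

On the other hand, a separable state of two spins has energy at least $-\s^2$, because the mean spin vector of a site has length at most $\s$ and $\Delta\le1$. The two-site states with energy at most $-\s^2-c$ thus form a compact set on which $E_{\rm sq}$ is positive. Therefore $E_{\rm sq}(\rho_{\{x,y\}})\ge c'>0$ for every edge $xy$, uniformly in $N$. Finally, $\partial\Omega$ contains at least $|\partial\Omega|/(4d)$ pairwise disjoint edges. The properties above give $\Ent_\Omega\ge c'|\partial\Omega|/(4d)$. \qed

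\subsection{Dyadic decomposition: Proof of Corollary~\ref{cor:sets}}

Enclose $\Omega$ in a cube $B$ of side $2^J$, where $L\le2^J<2L\le N$. For $0\le j\le J$, let $\Omega_j$ be the union of the dyadic subcubes of $B$ of side $2^j$ in which $\Omega$ has density larger than $\frac12$. Set $\Omega_{J+1}=\emptyset$. Then $\Omega_0=\Omega$, and the symmetric difference of $\Omega_j$ and $\Omega_{j+1}$ consists of some number $n_j$ of dyadic cubes of side $2^j$. We claim that
\begin{equation}\label{nj}
n_j\le C\,2^{-j(d-1)}|\partial\Omega| .
\end{equation}
For $j<J$, both $\Omega$ and its complement have density at least $2^{-d-1}$ in the parent of each of these cubes. By the isoperimetric inequality in a cube, this parent contains at least $c\,2^{j(d-1)}$ edges of $\partial\Omega$, which gives \eqref{nj}. For $j=J$, either $n_J=0$, or $n_J=1$ and $\Omega$ fills more than half of $B$. In the second case, $\Omega$ meets at least $2^{J(d-1)-1}$ lines parallel to the first axis, and each of them contains an edge of $\partial\Omega$.

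For disjoint sets $U,V$, subadditivity and the Araki--Lieb inequality give $|\Ent_{U\cup V}-\Ent_U|\le\Ent_V$. We pass from $\Omega_0$ to $\Omega_{J+1}$ by adding or removing one cube at a time. By Theorem~\ref{thm:ent} and \eqref{nj},
\[
\Ent_\Omega\le C\sum_{j=0}^Jn_j\,2^{j(d-1)}(1+j)^2\le C|\partial\Omega|(1+J)^3 .
\]
This proves the corollary. \qed

\appendix

\section{The Lee--Yang theorem with two complex sources}\label{sec:LY}

We prove Proposition~\ref{prop:LY} by the contraction method of Asano \cite{Asa,SF}, written for the half-plane $\HH$ instead of the disc.

\begin{defn}
A polynomial belongs to the class $\mathcal L$ if it is identically zero, or if it does not vanish when all its variables lie in $\HH$.
\end{defn}

This class is closed under products. By Hurwitz's theorem, it is also closed under limits of polynomials of bounded degree.

\begin{lem}\label{lem:contr}
Let $P=a_0+a_1z+a_2w+a_3zw$, where the $a_i$ are polynomials in other variables. If $P\in\mathcal L$, then its contraction $a_0+a_3$ belongs to $\mathcal L$.
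\end{lem}

\begin{proof}
Assume that $P\ne0$ and fix the other variables in $\HH$. Substituting $z=w=\frac{1+\zeta}{1-\zeta}$, we see that
\[
a_0(1-\zeta)^2+(a_1+a_2)(1-\zeta^2)+a_3(1+\zeta)^2
\]
has no zero for $|\zeta|<1$. Its constant coefficient $b_+=a_0+a_3+(a_1+a_2)$ is therefore non-zero, and its coefficient $b_-=a_0+a_3-(a_1+a_2)$ of $\zeta^2$ satisfies $|b_-|\le|b_+|$. Hence $b_++tb_-\in\mathcal L$ for $0\le t<1$, and we let $t\to1$.
\end{proof}

Consider a finite family of spins $\frac12$, with Pauli matrices $\sigma^i_j$ and $\sigma_j^\pm=(\sigma^1_j\pm i\sigma^2_j)/2$. Let $|I\rangle$ be the basis vector in which $I$ is the set of up spins. The \emph{symbol} of an operator $A$ is the polynomial
\[
\widehat A(z,w):=\sum_{I,I'}\langle I|A|I'\rangle\prod_{j\in I}z_j\prod_{j\in I'}w_j .
\]
We allow $A$ to depend polynomially on $u_\pm,v_\pm$, which are then counted among the variables. We call $A$ \emph{admissible} if $\widehat A\in\mathcal L$.

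The symbol of $AB$ is obtained from $\widehat A(z,w)\widehat B(z',w')$ by contracting each pair $(w_j,z'_j)$. Likewise, $\tr A$ is obtained from $\widehat A$ by contracting each pair $(z_j,w_j)$. By Lemma~\ref{lem:contr}, products of admissible operators are admissible, and their traces belong to $\mathcal L$. Tensor products of admissible operators are admissible too.

On two spins, let $\mathsf F$ be the operator which exchanges them, and let $\mathsf P=|\varphi\rangle\langle\varphi|$ with $\varphi=|{\uparrow\downarrow}\rangle+|{\downarrow\uparrow}\rangle$.

\begin{lem}\label{lem:gates}
Let $t\ge0$. The one-spin operators $1+tu\sigma^\pm$, where $u$ is a variable, and the two-spin operators $1+t\mathsf F$ and $1+t\mathsf P$ are admissible.
\end{lem}

\begin{proof}
The half-plane $\HH$ is stable under sums and inversion. The symbols of $1+tu\sigma^\pm$ are $z(z^{-1}+w+tu)$ and $w(w^{-1}+z+tu)$, which proves the first claim.

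Next, let $y_1,y_2\in\HH$. The image of $\HH$ under $\phi:x\mapsto\frac{x+y_1}{x+y_2}$ is a disc or a point, and it does not contain $0$. By convexity, $\phi(x_1)+t\phi(x_2)\ne0$ for $x_1,x_2\in\HH$. In other words,
\[
\Gamma(x_1,x_2,y_1,y_2):=(x_1+y_1)(x_2+y_2)+t(x_1+y_2)(x_2+y_1)
\]
has no zero in $\HH^4$. The symbols of $1+t\mathsf F$ and $1+t\mathsf P$ are, respectively,
\begin{align*}
(1+z_1w_1)(1+z_2w_2)+t(1+z_1w_2)(1+z_2w_1)&=w_1w_2\,\Gamma(z_1,z_2,w_1^{-1},w_2^{-1}),\\
(1+z_1w_1)(1+z_2w_2)+t(z_1+z_2)(w_1+w_2)&=w_1w_2\,\Gamma(z_1,w_2^{-1},w_1^{-1},z_2).
\end{align*}
Both belong to $\mathcal L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:LY}]
We realise the spin $\s$ at a site $x$ on the symmetric subspace of $2\s$ spins $\frac12$, with $S^i_x=\frac12\sum_{j\text{ at }x}\sigma^i_j$. This formula extends $H$, $T$, $Q$ and $M^\pm$ to the larger space. The extensions commute with the projection onto the original space, which is
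\[
\Pi=\lim_{t\to\infty}\exp\Big(t\sum_x\ \sum_{j<j'\text{ at }x}(\mathsf F_{jj'}-1)\Big).
\]
By Lemma~\ref{lem:gates} and the Lie--Trotter formula, the exponential of a combination of the $\mathsf F_{jj'}$ and $\mathsf P_{jj'}$ with non-negative coefficients is admissible. Hence $\Pi$ is admissible. So is $T$, by \eqref{h} and the identity
\[
\sigma^1_j\sigma^1_{j'}+\sigma^2_j\sigma^2_{j'}-\Delta\sigma^3_j\sigma^3_{j'}=(1-\Delta)\mathsf F_{jj'}+(1+\Delta)\mathsf P_{jj'}-1 ,
\]
since $|\Delta|\le1$. We set
\[
U_k(u_+,u_-):=\Big[\prod_j\Big(1+\frac{u_+\sigma_j^+}{2k}\Big)\Big(1+\frac{u_-\sigma_j^-}{2k}\Big)\Big]^k,\qquad
\ZZ_k:=\tr\big(\Pi\,T\,U_k(u_+,u_-)\,T\,U_k(v_+,v_-)\big).
\]
Every factor is admissible, so $\ZZ_k\in\mathcal L$. Since $\ZZ_k(0)=\tr(\Pi T^2)>0$, this polynomial has no zero in $\HH^4$. Its coefficients are real. Conjugating each factor by $e^{aQ}$ with $e^a=\lambda$ gives \eqref{inv}. Finally, $U_k(u_+,u_-)\to e^{u_+M^++u_-M^-}$ locally uniformly as $k\to\infty$, so that $\ZZ_k\to\ZZ$. As $\ZZ(0)>0$, Hurwitz's theorem shows that $\ZZ$ has no zero in $\HH^4$.
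\end{proof}

\end{document}
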